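\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Moduli of Smoothness and Uniqueness for Incompressible Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $1<p<\infty$, an integral test is shown to characterize the $L^p$ moduli
of smoothness, of first or second order, which force uniqueness for transport
by a divergence-free vector field. A sharp almost everywhere version of
Osgood's criterion for uniform second differences is also obtained.
\end{abstract}

\section{Introduction}\label{s1}

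Let $d\ge2$ and $\T^d=\R^d/\Z^d$. By a modulus we mean a continuous, increasing
and concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. Write
$\Delta^1_hf(x)=f(x+h)-f(x)$ and $\Delta^2_hf(x)=f(x+h)+f(x-h)-2f(x)$. For
$m=1,2$ and $1<p\le\infty$, put
$$
\|f\|_{m,p,\omega}=\|f\|_p+\sup_{h\ne0}\frac{\|\Delta^m_hf\|_p}{\omega(|h|)},
$$
and let $V^m_p(\omega)$ be the class of divergence-free vector fields $b$ on
$[0,1]\times\T^d$ with $\int_0^1\|b(t)\|_{m,p,\omega}\,dt<\infty$. We say that
$b$ has the \emph{uniqueness property} if the transport equation
\begin{equation}\label{tr}
\partial_t\rho+\dv(b\rho)=0,\qquad \rho(0)=\rho_0,
\end{equation}
has only one bounded distributional solution for each bounded $\rho_0$.
Solutions are always taken weakly continuous in time.

R.~DiPerna and P.-L.~Lions proved in \cite{DL} that all fields in
$V^1_p(\omega)$ have this property when $\omega(r)=r$. For $p=\infty$ it is
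enough that $\omega$ satisfies Osgood's condition $\int_0dr/\omega(r)=\infty$,
which has recently been shown to be sharp (\cite{CK}, \cite{LLT}). How far the
theory extends to fields with a general modulus in $L^p$ is a question raised
by G.~De~Philippis and L.~Franchi in \cite{DF}. They proved uniqueness for
bounded fields satisfying the pointwise estimate
\begin{equation}\label{haj}
|b(t,x)-b(t,y)|\le\omega(|x-y|)\,(g(t,x)+g(t,y)),\qquad g\in L^1_tL^p_x,
\end{equation}
where $\omega$ satisfies Osgood's condition and a mild regularity assumption.
We answer the question for the classes $V^m_p(\omega)$, and the answer is not
Osgood's condition. Let $p'$ be the conjugate exponent of $p$ and set
$$
\theta=1\quad\text{if } m=1,\qquad\qquad
\theta=\min\{1/2,\,1/p'\}\quad\text{if } m=2.
$$

\begin{theorem}\label{t1}
Let $1<p<\infty$, $m\in\{1,2\}$, and let $\omega$ be any modulus. Consider the
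condition
\begin{equation}\label{test}
\int_0^{1/2}\left(\frac{r\,(\log 1/r)^{\theta}}{\omega(r)}\right)^{p'}
\frac{dr}{r\log (1/r)}=\infty .
\end{equation}
\begin{enumerate}
\item[(a)] If \eqref{test} holds and $b\in V^m_p(\omega)$, then every bounded
solution of \eqref{tr} has constant $L^2$ norm, and $b$ has the uniqueness
property.
\item[(b)] If \eqref{test} fails, there is a bounded divergence-free field $b$,
continuous in $x$ and with $\sup_t\|b(t)\|_{m,p,\omega}<\infty$, which does not
have the uniqueness property.
\end{enumerate}
\end{theorem}

For $p=\infty$ and $m=1$, \eqref{test} is Osgood's condition. The case
$p=\infty$, $m=2$ is that of the Zygmund classes. Here the fields are continuous
in $x$, and one can ask about \emph{trajectories}, that is, absolutely continuous
solutions of $\gamma'(t)=b(t,\gamma(t))$.

\begin{theorem}\label{t2}
Let $\omega$ be a modulus. Consider the condition
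\begin{equation}\label{test2}
\int_0^{1/2}\frac{dr}{\omega(r)\sqrt{\log(1/r)}}=\infty .
\end{equation}
\begin{enumerate}
\item[(a)] Assume that \eqref{test2} holds and that
$\omega(r)/(r\sqrt{\log(1/r)})$ is monotone near $0$. If
$b\in V^2_\infty(\omega)$, then for almost every $x$ there is exactly one
trajectory with $\gamma(0)=x$, and $b$ has the uniqueness property.
\item[(b)] If \eqref{test2} fails, there is $b\in V^2_\infty(\omega)$ without the
uniqueness property, and several trajectories of $b$ start at each point of a
set of positive measure.
\end{enumerate}
\end{theorem}

Suppose, for instance, that $\omega(r)=r(\log1/r)^\alpha(\log\log1/r)^\beta$
near $0$. Then all fields in $V^m_p(\omega)$ have the uniqueness property if and
only if
$$
\alpha<\theta,\qquad\text{or}\qquad \alpha=\theta\ \text{ and }\ \beta\le1/p' .
$$
Thus being log-Lipschitz in $L^p$ suffices for every $p>1$. But the Osgood
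modulus with $\alpha=\beta=1$ does not suffice for any finite $p$, so
\eqref{haj} cannot be replaced by its integrated form. For $m=2$ and $p\ge2$ the
critical exponent is $\alpha=1/2$, while the theorems of \cite{CK} and
\cite{LLT} give no counterexample with $\alpha<1$. We do not treat $p=1$, and we
do not know whether the monotonicity assumption in Theorem~\ref{t2}(a) can be
dropped.

The exponent $1/2$ comes from cancellation among scales. The divided differences
of a function in a Zygmund class stay close to a dyadic martingale with
controlled increments, so $n$ scales contribute about $\sqrt n$ on average. For
this technique see \cite{AP}, \cite{M} and \cite{GN}. The pointwise information
it provides is, however, not enough for Theorem~\ref{t2}. If $L_k$ is the $k$-th
iterated logarithm of $1/r$, the modulus $rL_1^{1/2}L_2L_3$ satisfies
\eqref{test2}, but the Law of the Iterated Logarithm only bounds first
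differences by $rL_1L_2L_3^{3/2}$, which violates Osgood's condition. We avoid
this loss by estimating the volume of the neighbourhoods of a transported grid.

The theory of \cite{DL} was extended to $BV$ fields by L.~Ambrosio (\cite{A}).
Logarithmic estimates for the distance between trajectories are due to G.~Crippa
and C.~De~Lellis (\cite{CD}), and were adapted to \eqref{haj} in \cite{LL}.
Part~(a) of Theorem~\ref{t1} is close to the theorem of \cite{DF}. Its proof uses
their idea of averaging the energy flux over many scales, together with the heat
flow commutator of \cite{AT}; see also \cite{MS} and \cite{BCDJ}. The main
novelties here are the exact test, the matching counterexamples, and
Theorem~\ref{t2}(a). As in \cite{D} and \cite{EL}, non-uniqueness is obtained
from a loss of compactness. Alternating shears were used for this purpose in
\cite{EL} and \cite{LLT}, and negative moments of the distance between two
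particles are a standard tool for random shears (\cite{BCG}). Letting many scales
act at once is an idea which appears, in a different form, in \cite{CK}.

Section~\ref{s2} collects the estimates on second differences. The positive
parts of Theorems~\ref{t1} and~\ref{t2} are proved in Sections~\ref{s3}
and~\ref{s4}. A single construction, given in Section~\ref{s5}, yields both
negative parts.

Constants $c,C>0$ may depend on $d$, $p$ and $\omega$, and need not be the same
at each occurrence. Functions and sets on $\T^d$ are identified with periodic
ones on $\R^d$.

\section{Second Differences}\label{s2}

The following notation is used throughout. For $j=0,1,2,\dotsc$, let
$$
r_j=2^{-2^j},\qquad a_j=\frac{\omega(r_j)}{r_j},\qquad
\tau_j=\frac{2^{j\theta}}{a_j}.
$$
Note that $r_{j+1}=r_j^2$. By concavity, $\omega(r)/r$ is non-increasing and
$\omega(|h|)\le(1+|h|/r)\,\omega(r)$ for all $r>0$. On $[r_{j+1},r_j]$ the
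quotient in parentheses in \eqref{test} lies between $c\tau_{j+1}$ and $C\tau_j$,
and this interval has measure $\log2$ with respect to $dr/(r\log(1/r))$. So
\eqref{test} is equivalent to
\begin{equation}\label{sum}
\sum_j\tau_j^{p'}=\infty .
\end{equation}
The same is true of \eqref{test2}, with $\theta=1/2$ and $p'=1$.

Fix an even Schwartz function $\varphi$ whose Fourier transform is $1$ on
$\{|\xi|\le1/2\}$ and is supported in $\{|\xi|<1\}$. Given $f$, let $F_k$ be its
convolution with $2^{kd}\varphi(2^k\cdot)$. Then $F_0$ is constant. For an even
kernel $K$ one has $K*f-f\int K=\frac12\int K(h)\Delta_h^2f\,dh$. Hence, if
$\|f\|_{2,p,\omega}\le1$,
\begin{equation}\label{moll}
\|f-F_k\|_p\le C\omega(2^{-k}),\qquad \|D^2F_k\|_p\le C4^k\omega(2^{-k}).
\end{equation}
In particular, when $p=\infty$ we may and do take $f$ continuous. The first lemma
is a case of M.~F.~Timan's sharp form of Marchaud's inequality (\cite{T}).

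\begin{lemma}\label{l21}
Let $1<p<\infty$, $m\in\{1,2\}$ and $\|f\|_{m,p,\omega}\le1$. Then
$$
\|\Delta^1_hf\|_p\le C\,\frac{2^j}{\tau_j}\,(r_j+|h|),\qquad h\in\R^d,\quad j\ge0 .
$$
\end{lemma}

\begin{proof}
For $m=1$ this follows from the concavity of $\omega$, since $2^j/\tau_j=a_j$.
Let $m=2$, $n=2^j$ and $q=\min\{p,2\}$, so that $1/q=1-\theta$. The inequalities
of Littlewood--Paley and Bernstein, together with \eqref{moll}, give
$$
\|\nabla F_n\|_p\le C\Big(\sum_{k=1}^n\|\nabla(F_k-F_{k-1})\|_p^q\Big)^{1/q}
\le Cn^{1/q}a_j=C\,2^j/\tau_j .
$$
Also $\|f-F_n\|_p\le Ca_jr_j\le C2^jr_j/\tau_j$, and the lemma follows.
\end{proof}

For $p=\infty$ we need a localized estimate. Consider
$$
G_jf(x)=\sup_{|h|\ge r_j}\frac{|f(x+h)-f(x)|}{|h|}.
$$

\begin{lemma}\label{l22}
Let $\|f\|_{2,\infty,\omega}\le1$. Let $\Gamma\subset\T^d$ be a non-empty closed
set and $N_i=\{x:\dist(x,\Gamma)\le r_i\}$. Then, with $C$ independent of $\Gamma$,
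$$
\int_{N_j}G_{j+1}f\,dx\le C\,a_{j+1}\sum_{i=0}^j2^{i/2}|N_i|,\qquad j\ge0 .
$$
\end{lemma}

\begin{proof}
We may assume that $f$ is scalar. If $Q$ is the dyadic cube of side $2^{-k}$
containing $x$ and $\nu$ is its outer normal, define
$$
S_k(x)=\frac1{|Q|}\int_{\partial Q}f\,\nu .
$$
Inner faces cancel when $Q$ is subdivided, so $\{S_k\}$ is an $\R^d$-valued
dyadic martingale, and $S_0=0$ by periodicity. For a smooth function this
expression is the mean of the gradient over $Q$. Hence \eqref{moll} shows that
both $S_k(x)$ and $S_{k+1}(x)$ are within $C2^k\omega(2^{-k})$ of
$\nabla F_k(x)$. Using \eqref{moll} once more, we get
$$
|S_{k+1}-S_k|\le C2^k\omega(2^{-k}),\qquad
|f(x+h)-f(x)-S_k(x)\cdot h|\le C\omega(2^{-k})\quad\text{if }|h|\le2^{1-k}.
$$
The oscillation of $f$ is at most $C\omega(1)$, which takes care of $|h|\ge1$.
Therefore
$$
G_{j+1}f\le Ca_{j+1}+\sum_{i=0}^jM_i,\qquad
M_i=\max_{2^i\le k\le2^{i+1}}|S_k-S_{2^i}| .
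$$
On a dyadic cube $Q$ of side $r_i$, Doob's inequality and the orthogonality of
the increments give $\int_QM_i^2\le C2^ia_{i+1}^2|Q|$, and so
$\int_QM_i\le C2^{i/2}a_{i+1}|Q|$. For $i\le j$, the cubes of side $r_i$ which
meet $N_j$ lie within distance $(1+\sqrt d)r_i$ of $\Gamma$. Taking a maximal
$r_i$-separated subset of $\Gamma$, one sees that their total measure is at most
$C|N_i|$. It remains to add over these cubes and over $i$.
\end{proof}

\section{Energy Flux}\label{s3}

In this section $1<p<\infty$. Let $P_s=e^{s\Delta}$ be the heat semigroup and
write $f_s=P_sf$ for $s>0$. Given a divergence-free field $b$ and a bounded
function $\rho$ on $\T^d$, consider
$$
\Pi(s)=\int\nabla\rho_s\cdot P_s(b\rho)\,dx=\int\nabla\rho_s\cdot R_s\,dx,
\qquad R_s=P_s(b\rho)-b_s\rho_s .
$$
The two integrals agree because $\dv b_s=0$. Put $s_j=r_j^2$. For $j\ge3$, let
$\nu_j$ be the probability measure $(2^{j-1}\log2)^{-1}ds/s$ on
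$[s_{j-1},s_{j-2}]$, and let $\Pi_j=\int\Pi(s)\,d\nu_j(s)$.

\begin{proposition}\label{p31}
If $\|b\|_{m,p,\omega}\le1$ and $\|\rho\|_\infty\le1$, then
$\sum_{j\ge3}|\tau_j\Pi_j|^{p'}\le C$.
\end{proposition}

\begin{proof}
Fix $j$ and write $L=2^j/\tau_j$ and $\sigma=s_j$. Integrating the estimate of
Lemma~\ref{l21} against the heat kernel and its gradient, we obtain
$$
\|R_\sigma\|_1\le CLr_j,\qquad \|\nabla b_\sigma\|_p\le CL .
$$
By the maximal theorem, $G=\sup_{u\ge\sigma}|\nabla b_u|$ satisfies
$\|G\|_p\le CL$. Since $(\partial_u-\Delta)R_u=2(\nabla b_u)\nabla\rho_u$, one has
$$
R_s=P_{s-\sigma}R_\sigma+2\int_\sigma^sP_{s-u}\big((\nabla b_u)\nabla\rho_u\big)\,du,
\qquad s\ge\sigma .
$$
For $s\ge s_{j-1}$ we have $\|\nabla\rho_s\|_\infty\le C/r_{j-1}$, and thus
$$
|\Pi(s)|\le CLr_{j-1}+2\int G\int_\sigma^s|\nabla\rho_{2s-u}|\,|\nabla\rho_u|\,du\,dx .
$$
Integrate with respect to $\nu_j$. The substitution $v=2s-u$ turns $ds/s$ into
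$dv/(u+v)$. By Hilbert's inequality, the kernel $1/(u+v)$ is bounded on
$L^2(0,\infty)$. Applying this at each $x$, and then H\"older's inequality, we get
\begin{equation}\label{flux}
\tau_j|\Pi_j|\le C2^jr_{j-1}+C\|H_j\|_{2p'}^2,\qquad
H_j^2=\int_{s_j}^{2s_{j-2}}|\nabla\rho_u|^2\,du .
\end{equation}

Let $\eta_j=\rho_{s_{j+1}}-\rho_{s_{j-3}}$. The usual bounds for the heat kernel give
$$
|\nabla P_u(\rho-\eta_j)|\le Cs_{j+1}u^{-3/2}+Cs_{j-3}^{-1/2}.
$$
The square of the right hand side has integral at most $Cs_{j-3}$ over
$[s_j,2s_{j-2}]$. So
$$
H_j\le\Big(\int_0^\infty|\nabla P_u\eta_j|^2\,du\Big)^{1/2}+Cr_{j-3}.
$$
The Littlewood--Paley function on the right is bounded on $L^{2p'}$. Since
$|\eta_j|\le2$, it follows that
$$
\|H_j\|_{2p'}^{2p'}\le C\|\eta_j\|_{2p'}^{2p'}+Cr_{j-3}\le C\|\eta_j\|_2^2+Cr_{j-3}.
$$
The Fourier multipliers which map $\rho$ to $\eta_j$ take values in $[0,1]$, and
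their sum over $j$ is at most $4$. Hence $\sum_j\|\eta_j\|_2^2\le4$, and
\eqref{flux} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(a)]
Let $\rho$ be a solution with $|\rho|\le1$, and put
$E_j(t)=\int\|P_s\rho(t)\|_2^2\,d\nu_j(s)$. By \eqref{tr}, $E_j$ is absolutely
continuous and $E_j'=2\Pi_j$, where $\Pi_j$ is computed from $b(t)$ and $\rho(t)$.
Proposition~\ref{p31} and Minkowski's inequality give
$$
\Big(\sum_{j\ge3}\tau_j^{p'}|E_j(t)-E_j(0)|^{p'}\Big)^{1/p'}
\le C\int_0^1\|b(u)\|_{m,p,\omega}\,du<\infty .
$$
As $j\to\infty$, $E_j(t)-E_j(0)$ tends to $\|\rho(t)\|_2^2-\|\rho(0)\|_2^2$. By
\eqref{sum} this limit must vanish. Uniqueness follows by considering the
difference of two solutions.
\end{proof}

\section{Trajectories}\label{s4}

In this section $m=2$, $p=\infty$ and $b\in V^2_\infty(\omega)$. Using
$\int_0^t(1+\|b(u)\|_{2,\infty,\omega})\,du$ as a new time variable, we may assume
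that $b$ is defined on an interval $[0,T]$ and that
$\|b(t)\|_{2,\infty,\omega}\le1$ for every $t$. By Carath\'eodory's theorem,
trajectories through any point exist on all of $[0,T]$. As curves in $\T^d$ they
form a compact set for uniform convergence. We lift them to $\R^d$ when convenient.

We shall use Ambrosio's superposition principle (\cite{A},
\cite[Theorem~3.4]{AC}): if $b$ is a bounded Borel field and $\rho$ is a solution
of \eqref{tr} consisting of probability densities, there is a probability measure
on the set of trajectories under which $\gamma(t)$ has density $\rho(t)$ for every
$t$. Let $\mathbf P$ be such a measure for the solution $\rho\equiv1$. Put
$\tau_j^*=\min_{i\le j}\tau_i$.

\begin{proposition}\label{p41}
There is $c_0>0$ with the following property. Let $J\ge1$ be an integer and let
$[t_0,t_1]\subset[0,T]$ have length $\delta\le c_0J\tau^*_{2J}$. Then there is a
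closed set $E\subset\T^d$ with $|E|\le C2^{-J/8}$ such that any two trajectories
with $\gamma_0(t_0)\notin E$ and $|\gamma_0(t_0)-\gamma_1(t_0)|\le r_{2J}$ satisfy
$|\gamma_0(t_1)-\gamma_1(t_1)|\le r_J$.
\end{proposition}

\begin{proof}
Divide $\T^d$ into cubes of side $r_J/d$ and let $\Gamma$ be the union of their
boundaries. If $\gamma$ is a trajectory, call $\xi(t)=\gamma(t_1-t)$,
$0\le t\le\delta$, a backward trajectory. Let $\Gamma(t)$ be the set of points
reached at time $t$ by backward trajectories starting on $\Gamma$, and put
$$
N_j(t)=\{x:\dist(x,\Gamma(t))\le r_j\},\qquad u_j(t)=|N_j(t)| .
$$
The sets $\{(t,x):x\in N_j(t)\}$ are compact. We take $E=N_{2J}(\delta)$, and first
estimate its measure.

Let $\xi$ be a backward trajectory with $\xi(t)\in N_{j+1}(t)$ and
$\xi(0)\notin N_j(0)$. There is a backward trajectory $\zeta$ starting on $\Gamma$
with $|\xi(t)-\zeta(t)|\le r_{j+1}$, and necessarily $|\xi(0)-\zeta(0)|>r_j$. So
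there is a time interval in which $|\xi-\zeta|$ goes from $r_j$ to $r_{j+1}$ while
staying between these values. In this interval $\xi(s)\in N_j(s)$, and the
derivative of $\log|\xi-\zeta|$ is bounded in absolute value by $G(s,\xi(s))$, where
$G(s,\cdot)=G_{j+1}b(t_1-s)$. Hence every backward trajectory satisfies
$$
\mathbf 1_{N_{j+1}(t)}(\xi(t))\le\mathbf 1_{N_j(0)}(\xi(0))
+\frac1{2^j\log2}\int_0^t\mathbf 1_{N_j(s)}(\xi(s))\,G(s,\xi(s))\,ds .
$$
Integrate with respect to $\mathbf P$ and apply Lemma~\ref{l22}. Since
$a_{j+1}=2^{(j+1)/2}/\tau_{j+1}$, we obtain
\begin{equation}\label{system}
u_{j+1}(t)\le u_j(0)+\frac C{\tau_{j+1}}\int_0^t\sum_{i=0}^j2^{(i-j)/2}u_i(s)\,ds .
\end{equation}
Now $u_j(0)\le\min\{1,Cr_j/r_J\}\le C2^{(J-j)/4}$ for every $j$, and $u_0(t)\le1$.
Thus \eqref{system} shows that $Z(t)=\max_{0\le j\le2J}2^{j/4}u_j(t)$ satisfies
$$
Z(t)\le C2^{J/4}+\frac C{\tau^*_{2J}}\int_0^tZ(s)\,ds .
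$$
If $c_0$ is small enough, Gronwall's lemma gives $Z(\delta)\le C2^{3J/8}$.
Therefore $|E|\le2^{-J/2}Z(\delta)\le C2^{-J/8}$.

Suppose now that $|\gamma_0(t_0)-\gamma_1(t_0)|\le r_{2J}$ and
$|\gamma_0(t_1)-\gamma_1(t_1)|>r_J$. We show that $\gamma_0(t_0)\in E$ by the
classical argument behind Kneser's theorem. Let $b^\varepsilon$ be mollifications
of $b$ in $x$. They converge uniformly, by \eqref{moll}. Put
$e_i(t)=(b-b^\varepsilon)(t,\gamma_i(t))$ and, for $0\le\lambda\le1$, solve
$$
y_\lambda'=b^\varepsilon(t,y_\lambda)+(1-\lambda)e_0+\lambda e_1,\qquad
y_\lambda(t_0)=(1-\lambda)\gamma_0(t_0)+\lambda\gamma_1(t_0).
$$
Then $\lambda\mapsto y_\lambda(t_1)$ is a continuous path from $\gamma_0(t_1)$ to
$\gamma_1(t_1)$. The cubes of the grid have diameter less than $r_J$, so this path
meets $\Gamma$ at some $\lambda=\lambda(\varepsilon)$. Letting $\varepsilon\to0$ and
using the Arzel\`a--Ascoli theorem, we find a trajectory of $b$ which lies on the
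segment $[\gamma_0(t_0),\gamma_1(t_0)]$ at time $t_0$ and on $\Gamma$ at time $t_1$.
Hence $\dist(\gamma_0(t_0),\Gamma(\delta))\le r_{2J}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(a)]
The sequence $\tau_j$ is eventually monotone. So either $\tau^*_j\ge c\tau_j$ for
all $j$, or $\tau_j^*\ge c$ for all $j$. In both cases $\sum\tau^*_j=\infty$, and
Cauchy's condensation test gives $\sum_l2^l\tau^*_{2^{l+1}}=\infty$. Given
$t\in(0,T]$ and $n\ge1$, we can therefore choose times
$$
t=t_n>t_{n+1}>\dots>t_N=0,\qquad t_l-t_{l+1}\le c_02^l\tau^*_{2^{l+1}} .
$$
Let $E_l$ be the set given by Proposition~\ref{p41} for $J=2^l$ and the interval
$[t_{l+1},t_l]$. Outside a set of $\mathbf P$-measure at most
$C\sum_{l\ge n}2^{-2^l/8}$, a trajectory $\gamma$ satisfies
$\gamma(t_{l+1})\notin E_l$ for all $l$. Let $\gamma$ be such a trajectory and let
$\tilde\gamma$ be any trajectory with $\tilde\gamma(0)=\gamma(0)$. Applying the
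proposition for $l=N-1,\dots,n$, we get $|\gamma(t)-\tilde\gamma(t)|\le r_{2^n}$.

Let $n\to\infty$, and then let $t$ run through a countable dense set. It follows
that $\mathbf P$-almost every $\gamma$ is the only trajectory starting at
$\gamma(0)$. The set of initial points of more than one trajectory is
$\sigma$-compact, and $\gamma(0)$ is uniformly distributed. So this set has measure
zero.

Finally, let $\rho$ be a bounded solution of \eqref{tr}. After adding a constant and
normalizing, it consists of probability densities. By the superposition principle,
$\rho(t)\,dx$ is the image of $\rho_0\,dx$ under the almost everywhere unique flow.
Thus $\rho$ is determined by $\rho_0$.
\end{proof}

\section{Sharpness}\label{s5}

\begin{proposition}\label{p51}
Let $1<p\le\infty$, $m\in\{1,2\}$ and $\sum_j\tau_j^{p'}<\infty$. Then there is a
bounded divergence-free field $b$, continuous in $x$ and with
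$\sup_t\|b(t)\|_{m,p,\omega}<\infty$, which does not have the uniqueness property.
\end{proposition}

This contains Theorem~\ref{t1}(b). It also gives Theorem~\ref{t2}(b) because, as we
have just seen, almost everywhere uniqueness of trajectories implies the uniqueness
property. It is enough to take $d=2$, since one can add variables on which nothing
depends, and components equal to zero. By rescaling, any bounded time interval may
be used.

\subsection{Random shears}

For $k\ge1$, define the set of integers
$$
K_k=\{k,k+1,\dots,2k-1\}\quad\text{if $m=2$ and $p>2$},\qquad\quad
K_k=\{k\}\quad\text{otherwise}.
$$
Let $A\ge1$ be an absolute constant, fixed in Lemma~\ref{l53} below, and consider
$$
U_k(y)=\frac A{\sqrt{\#K_k}}\sum_{l\in K_k}2^{-l}
\big(\alpha_{k,l}\cos(2\pi2^ly)+\beta_{k,l}\sin(2\pi2^ly)\big).
$$
Define $\tilde U_k$ in the same way with new coefficients. All the coefficients
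are independent and uniformly distributed in $[-1,1]$. Let $\Phi_k$ be the area
preserving map of $\T^2$ obtained by applying first
$x\mapsto(x_1+U_k(x_2),x_2)$ and then $x\mapsto(x_1,x_2+\tilde U_k(x_1))$.

Write $\langle y\rangle=\dist(y,\Z)$ for $y\in\R$, and
$W(z)=\max\{\langle z_1\rangle,\langle z_2\rangle\}^{-1/2}$ for $z\in\T^2$.

\begin{lemma}\label{l52}
Let $\zeta=\sum c_i\alpha_i$ be a finite sum, where the $\alpha_i$ are independent and
uniform in $[-1,1]$, and let $\sigma=(\sum c_i^2)^{1/2}$. There is an absolute
constant $C_1\ge1$ such that
$$
\E\,\langle y+\zeta\rangle^{-1/2}\le C_1\big(1+\max\{\sigma,\langle y\rangle\}^{-1/2}\big),
\qquad y\in\R .
$$
\end{lemma}

\begin{proof}
We may assume $\sigma>0$. The density $\phi$ of $\zeta$ is even and log-concave. So it
is non-increasing on $(0,\infty)$ and $\phi(x)\le1/(2|x|)$. Moreover
$\phi\le1/\sigma$, because hyperplane sections of a unit cube have volume at most
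$\sqrt2$ (\cite{B}). In the sum $\sum_{n\in\Z}\phi(x+n)$, single out the nearest
term on each side of the origin and compare the others with $\int\phi$. This gives
$$
\sum_{n\in\Z}\phi(x+n)\le1+\min\{2/\sigma,\,1/\langle x\rangle\}.
$$
If $\langle y+x\rangle\le\varepsilon\le\langle y\rangle/2$, then
$\langle x\rangle\ge\langle y\rangle/2$. Hence the probability that
$\langle y+\zeta\rangle\le\varepsilon$ is at most
$2\varepsilon(1+2/\langle y\rangle)$, a bound which is trivial when
$\varepsilon>\langle y\rangle/2$. This probability is also at most
$2\varepsilon(1+2/\sigma)$. Integrating the distribution function gives the lemma.
\end{proof}

\begin{lemma}\label{l53}
Let $A=16C_1^4$. For $k\ge1$ and distinct points $x,y\in\T^2$, one has
$$
\E\,W(\Phi_k(x)-\Phi_k(y))\le\tfrac14W(x-y)+C2^k .
$$
\end{lemma}

\begin{proof}
An increment $U_k(u+h)-U_k(u)$ is a sum as in Lemma~\ref{l52}, with
$$
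\sigma^2=\frac{4A^2}{\#K_k}\sum_{l\in K_k}4^{-l}\sin^2(\pi2^lh).
$$
Therefore
\begin{equation}\label{sigma}
\sigma\ge A\langle h\rangle\qquad\text{if }\langle h\rangle\le4^{-k}.
\end{equation}
The same holds for $\tilde U_k$. Let $z=x-y$. Denote by $(z_1',z_2)$ the difference of
the two points after the first shear, and by $z'=(z_1',z_2')$ the difference after both.

If $\langle z_2\rangle>4^{-k}$, Lemma~\ref{l52} applied to the second shear gives
$\E W(z')\le\E\langle z_2'\rangle^{-1/2}\le C_1(1+2^k)$.

If $\langle z_2\rangle\le4^{-k}$, Lemma~\ref{l52} and \eqref{sigma} give
$\E\langle z_1'\rangle^{-1/2}\le C_1(1+W(z))$. Now condition on the first shear. When
$\langle z_1'\rangle>4^{-k}$ we have $W(z')\le2^k$. Otherwise \eqref{sigma} applies
again, and the conditional expectation of $W(z')$ is at most
$C_1(1+(A\langle z_1'\rangle)^{-1/2})$. Altogether,
$$
\E W(z')\le2^k+C_1+C_1^2A^{-1/2}(1+W(z)),
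$$
and $C_1^2A^{-1/2}=1/4$.
\end{proof}

\subsection{The vector field}

The map $\Phi_k$ will be carried out on one thin strip at a time, so that different
scales can act simultaneously on disjoint strips. We first choose their widths. Let
$\mu_j=\sup_i2^{-|i-j|/2}\tau_i^{p'}$. Then $\sum\mu_j<\infty$, $\mu_j\ge\tau_j^{p'}$
and $\mu_i\le2^{|i-j|/2}\mu_j$. For $2^j\le k<2^{j+1}$, put
$\ell_k=1/\lceil2^j/\mu_j\rceil$, which is comparable to $2^{-j}\mu_j$. For all
$k,n\ge1$ one has
\begin{equation}\label{ell}
\sum_{i}\ell_i<\infty,\qquad \ell_n\le C\max\{1,k/n\}^{3/2}\,\ell_k ,
\end{equation}
and in particular $\ell_k\ge ck^{-3/2}$. Moreover, if $2^j\le n<2^{j+1}$,
\begin{equation}\label{ell2}
n^{\theta-1/p'}\ell_n^{-1/p'}\le Ca_j\le C\,\omega(r)/r,\qquad 0<r\le2^{-n}.
\end{equation}
For every choice of the coefficients, $|U_k|,|\tilde U_k|\le C2^{-k}$. Fix $k_0$ so large
that this bound is at most $2^{-k/2}$ for $k\ge k_0$, and that
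\begin{equation}\label{small}
\sum_{k\ge k_0}4\cdot2^{-k/2}/\ell_k\le1/8 .
\end{equation}

Let $k\ge k_0$ and divide $[0,1)$ into half-open intervals $I$ of length $\ell_k$. For
each $I$ take a smooth function $0\le\chi\le1$, compactly supported in the interior of
$I$, equal to $1$ at the points of $I$ at distance at least $2^{-k/2}$ from its ends,
and with $|\chi^{(i)}|\le C2^{ik/2}$ for $i\le3$. Let $\mathcal U_k$ be the primitive of
$U_k$ with mean zero, so that $|\mathcal U_k|\le C4^{-k}$. The fields
\begin{equation}\label{blocks}
\big(\chi(x_1)U_k(x_2),\,-\chi'(x_1)\mathcal U_k(x_2)\big)
\qquad\text{and}\qquad\big(0,\,\chi(x_1)\tilde U_k(x_1)\big)
\end{equation}
are divergence-free and supported in the strip $I\times\T$. Put
$T_k=\ell_k+2\sum_{i>k}\ell_i$. On the first half of the time interval $T_k+I$, let $b_k$
be $2/\ell_k$ times the first field in \eqref{blocks}. On the second half, let it be
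$2/\ell_k$ times the second one. We call this the \emph{move} $(k,I)$. Set $b_k=0$ at
all other times, and define
$$
b^n=\sum_{k=k_0}^nb_k,\qquad b=\sum_{k\ge k_0}b_k,\qquad 0\le t\le T=T_{k_0}+1 .
$$
Since $|b_k|\le Ck^{3/2}2^{-k}$, the series converges uniformly. So $b$ is bounded,
divergence-free and continuous in $x$.

Let $(k,I)$ and $(k',I')$ be moves with $k'>k$ and $I\cap I'\ne\emptyset$. Then
$\sup I'-\inf I\le\ell_k+\ell_{k'}\le T_k-T_{k'}$, so $(k',I')$ is over when $(k,I)$
begins. This has two consequences. First, at each time the fields $b_k(t)$ have
pairwise disjoint supports. Second, since moves in disjoint strips commute, the flow
of $b^n$ from time $0$ to time $T$ is
$$
X^n=\Psi_{k_0}\circ\Psi_{k_0+1}\circ\dots\circ\Psi_n,
$$
where $\Psi_k$ is the flow of $b_k$ from time $0$ to time $T$.

A point whose first coordinate is at distance more than $2\cdot2^{-k/2}$ from
$\ell_k\Z$ stays in the region $\{\chi=1\}$ during its move. At such points
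$\Psi_k=\Phi_k$. All these maps preserve area, so \eqref{small} gives
\begin{equation}\label{XY}
|\{X^n\ne Y^n\}|\le1/8,\qquad\text{where }Y^n=\Phi_{k_0}\circ\dots\circ\Phi_n .
\end{equation}

\subsection{Smoothness}

We show that $\|\Delta^m_hb(t)\|_p\le C\omega(|h|)$ for all $t$ and $h$, and for every
choice of the coefficients. As $b$ is bounded, we may assume $2^{-n-1}<|h|\le2^{-n}$
with $n\ge1$. Let $v$ be either field in \eqref{blocks}. We claim that
$|\Delta^m_hv|\le C|h|w_k$, where
$$
w_k=\begin{cases}
\min\{1,\,2^{n-k}\}, & m=1,\\
2^{-|k-n|}, & m=2,\ p\le2,\\
\min\{4^k2^{-n},\,k^{-1/2},\,2^{n-k}\}, & m=2,\ p>2 .
\end{cases}
$$
In the first two cases this follows from $|D^iv|\le C2^{(i-1)k}$, $i=0,1,2$. In the third
case $|v|\le C2^{-k}$ and $|D^2v|\le C4^k$, which give two of the bounds. For the
remaining one, note that for $y\in\R$
$$
|\Delta^2_yU_k|\le Ck^{-1/2}\sum_l\min\{2^{-l},2^ly^2\}\le Ck^{-1/2}|y| ,
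$$
and likewise for $\tilde U_k$. Moreover $\Delta^2_h(\chi U_k)$ differs from
$\chi\Delta_h^2U_k$ by at most $2|h|\|\chi'\|_\infty\|U_k\|_\infty\le C2^{-k/2}|h|$, the
same holds for $\tilde U_k$, and $\chi'\mathcal U_k$ has Lipschitz constant at most
$C2^{-k/2}$. This proves the claim.

The function $\Delta^m_hb_k(t)$ is supported in a set of measure at most $3\ell_k$, so
its $L^p$ norm is at most $C|h|w_k\ell_k^{-1/p'}$. Since the $b_k(t)$ have disjoint
supports, at most three of these functions are non-zero at any point. Hence
\eqref{ell} gives
$$
\|\Delta^m_hb(t)\|_p\le C|h|\,\ell_n^{-1/p'}\,
\big\|\big(w_k\max\{1,k/n\}^{3/2}\big)_k\big\|_{\ell^p}.
$$
In the first two cases the last norm is at most $Cn^{1/p}$ and $C$, respectively. In the
third case $w_k\le2n^{-1/2}$ for $k\le2n$ and $w_k\le2^{-k/2}$ for $k>2n$, so the norm is
at most $Cn^{1/p-1/2}$. In every case the exponent of $n$ equals $\theta-1/p'$. Thus
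\eqref{ell2} gives the desired estimate.

\subsection{Loss of uniqueness}

Let $z_n=(16^{-n},0)$, so that $W(z_n)=4^n$. The maps $\Phi_k$ are independent. Iterating
Lemma~\ref{l53}, we get for every $x\in\T^2$ and $n\ge k_0$
$$
\E\,W\big(Y^n(x+z_n)-Y^n(x)\big)\le4^{k_0-1}+C\sum_{k\ge k_0}4^{k_0-k}2^k\le C_2,
$$
where $C_2$ does not depend on $n$ or $x$. Choose $x$ uniformly at random, independently
of the coefficients. By Markov's inequality and \eqref{XY}, one has
$W(X^n(x+z_n)-X^n(x))\le4C_2$ with probability at least $1/2$. Let
$$
f(x)=(\cos2\pi x_1,\ \sin2\pi x_1,\ \cos2\pi x_2,\ \sin2\pi x_2).
$$
Since $|f(x)-f(y)|\ge W(x-y)^{-2}$, it follows that
\begin{equation}\label{sep}
\E\int_{\T^2}|f(X^n(x+z_n))-f(X^n(x))|^2\,dx\ge c>0,\qquad n\ge k_0 .
\end{equation}
Whenever the sequence $\{f\circ X^n\}$ is relatively compact in $L^2$, the integral in
\eqref{sep} tends to $0$. By bounded convergence this cannot happen for every choice of the
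coefficients. So we can fix the coefficients, a component $g$ of $f$, and a subsequence
along which $g\circ X^n$ converges weakly but not strongly in $L^2$. Call the limit
$\rho_0$. Since $\|g\circ X^n\|_2=\|g\|_2$, one has $\|\rho_0\|_2<\|g\|_2$.

The field $b^n$ is Lipschitz in $x$, uniformly in $t$. Let $\rho^n$ and $\tilde\rho^n$ be
the solutions of its transport equation with initial data $g\circ X^n$ and $\rho_0$. Then
$\rho^n(T)=g$ and $\|\tilde\rho^n(T)\|_2=\|\rho_0\|_2$. Both sequences are bounded by $1$
and weakly equicontinuous in time, and $b^n\to b$ uniformly. Along a further subsequence
they converge weakly, at every time, to bounded solutions $\rho$ and $\tilde\rho$ of
\eqref{tr} with the same datum $\rho_0$. But
$$
\|\tilde\rho(T)\|_2\le\|\rho_0\|_2<\|g\|_2=\|\rho(T)\|_2 .
$$
So $\rho\ne\tilde\rho$, and Proposition~\ref{p51} is proved. \qed

\end{document}
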